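\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[The flatness length of random curves in the plane]{The flatness length of almost length-minimizing random curves in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study local minimizers of the planar perimeter perturbed by a random field of amplitude $\eps$, a continuum version of the Random Field Ising Model at zero temperature. Ried and Wagner showed that the phase boundaries are flat on lengths $L$ with $\log L\ll\eps^{-4/13}$ and raised the question of the optimal exponent. We prove that it is $2/3$. More precisely, for all boundary conditions and $\log(1/\eps)\ll\log L\ll\eps^{-4/3}$, the angle of the normal along a phase boundary crossing a ball of radius $L$ has oscillation of exact order $\eps^{2/3}\log L$. In the mean square sense, flatness persists up to $\log L\sim\eps^{-4/3}$.
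\end{abstract}
\maketitle

\section{Introduction}

In two dimensions, an arbitrarily weak random field destroys the long-range order of the Ising model. This was predicted by Imry and Ma \cite{IM} and proved by Aizenman and Wehr \cite{AW}. For a field of amplitude $\eps$, Ding and Wirth \cite{DW} showed that boundary conditions lose their influence at a length $L_*$ with $\log L_*\sim\eps^{-4/3}$.\footnote{We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$, and $A\sim B$ if $A\lesssim B\lesssim A$. The letters $c$ and $C$ denote positive universal constants that may change from line to line.} We determine a second, much shorter length: the one at which phase boundaries stop being flat.

We work with the model of Ried and Wagner \cite{RW},
\begin{equation}\label{energy}
E(m,U)=\int_{\overline U}|\nabla m|-\eps\int_U\xi m ,
\end{equation}
where $m$ has locally bounded variation and values in $\{-1,+1\}$, and $\xi$ is white noise with a cut-off at scale one (Section~\ref{s:noise}). Let $J_m$ be the jump set and $\nu$ its normal. For $x\in J_m$, the average normal $\bar\nu_1(x)$ is the unit vector in the direction of $\int_{B_1(x)}\nabla m$. Put $|x|_+=\max\{|x|,2\}$. By \cite[Theorem~1.1]{RW}, with any prescribed probability $p_0<1$, local minimizers satisfy
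\begin{equation}\label{RW}
|\bar\nu_1(x)-\bar\nu_1(y)|\lesssim_{p_0}\eps^{\frac12}\big(\log(|x|_++|y|_+)\big)^{\frac14}\big(\log|x-y|_+\big)^{\frac{11}8}
\end{equation}
in a ball whose radius has logarithm of order $\eps^{-4/13}$. Ried and Wagner expected that the exponent $\frac4{13}$ could be improved, and left its optimal value open. Our main result is the following.

\begin{theorem}\label{thm}
There are universal constants $0<c<1<C$ with the following property. Let $\eps\le c$, $R\ge24$ and $\log R\le\lambda\le c\eps^{-2}$. With probability at least $1-e^{-\lambda}$, the statements below hold for every ball $B_r(z)\subset B_R$ with $24\le r\le\exp(c\eps^{-4/3})$ and every local minimizer $m$ of \eqref{energy} in $B_r(z)$.

The set $J_m\cap B_{r/8}(z)$ is empty or lies on a single component of $J_m$, which is not a loop. Let $\theta$ be a continuous determination of the tangent angle on this component.
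\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For all $x,y\in J_m\cap B_{r/8}(z)$ the average normals are well defined, and
\begin{equation}\label{upper}
|\bar\nu_1(x)-\bar\nu_1(y)|+|\theta(x)-\theta(y)|\le C\eps^{\frac23}\lambda^{\frac13}\big(\log|x-y|_+\big)^{\frac23}.
\end{equation}
\item Every arc $\gamma\subset J_m\cap B_{r/8}(z)$ of length $\ell\ge\eps^{-6}$ satisfies
\begin{equation}\label{lower}
\max_\gamma\theta-\min_\gamma\theta\ge c\,\eps^{\frac23}\log\ell .
\end{equation}
If $\log\ell\ge C\eps^{-2/3}$, then $\nu$ takes every value in $\mathbb S^1$ on $\gamma$, and there are $x,y\in\gamma$ with $|\bar\nu_1(x)-\bar\nu_1(y)|\ge1$.
\item If $\gamma$ is as in \eqref{lower} and $\lambda\le c(\log\ell)^{3/2}$, then
\[
\min_{\bar\nu\in\mathbb S^1}\frac1\ell\int_\gamma|\nu-\bar\nu|^2\sim\eps^{\frac43}\log\ell .
\]
\end{enumerate}
\end{theorem}

Take $r=R$ and $\lambda=\log R$, with $\eps^{-7}\le R\le\exp(c\eps^{-4/3})$. Then, with probability at least $1-1/R$, along every phase boundary that meets $B_{R/16}$ the angle has oscillation $\sim\eps^{2/3}\log R$ in $B_{R/8}$. Phase boundaries are therefore flat if $\log R\ll\eps^{-2/3}$, and none of them is flat if $\log R\gg\eps^{-2/3}$. Thus \emph{the optimal exponent is $\frac23$}. In particular, uniform flatness does not extend to the correlation length $L_*$, although by (iii) flatness in the mean does.

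The upper bound can be put in the form of \eqref{RW}.

\begin{corollary}\label{cor}
Let $0<p_0<1$ and $\eps\le\eps_0(p_0)$. With probability at least $p_0$, for all $32\le R\le\exp(c\eps^{-4/3})$, all local minimizers $m$ in $B_R$ and all $x,y\in J_m\cap B_{R/16}$,
\[
|\bar\nu_1(x)-\bar\nu_1(y)|\lesssim_{p_0}\eps^{\frac23}\big(\log(|x|_++|y|_+)\big)^{\frac13}\big(\log|x-y|_+\big)^{\frac23}.
\]
\end{corollary}

The heuristic picture is that the direction of the curve changes by about $\pm\eps^{2/3}$ from one dyadic scale to the next. At a typical point the signs cancel, which gives (iii). At exceptional points they add up, as for the maximum of a branching random walk, and there the curve spirals. Note that \eqref{upper} and \eqref{lower} match when $\lambda\sim\log\ell$. We do not prove a matching lower bound for $\lambda\gg\log\ell$.

\subsection{Assumptions on the noise}\label{s:noise}
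We treat both noises of \cite{RW}. They have the form $\xi=\Pi\zeta$, where $\zeta$ is white noise and $\Pi$ is an orthogonal projection in $L^2(\R^2)$. For the \emph{discretized} noise, $\Pi$ averages over the unit squares centered at $\Z^2$. For the \emph{regularized} noise, $\Pi$ keeps the frequencies $|k|\le\sqrt{4\pi}$. We write $\xi(f)=\int\xi f$. In both cases
\begin{equation}\label{cutoff}
\|\Pi f\|_2^2\lesssim\int\Big(\int_{B_2(x)}|f|\Big)^2dx,\qquad
\|f-\Pi f\|_2^2\lesssim\int\Big(\int_{B_2(x)}|\nabla f|\Big)^2dx .
\end{equation}
For the discretized noise, the first bound is immediate and the second is the Poincar\'e--Sobolev inequality. For the regularized noise, let $\phi$ be the uniform probability density on $B_{1/4}$. Comparing Fourier multipliers gives $\|\Pi f\|_2\lesssim\|\phi*f\|_2$ and $\|f-\Pi f\|_2\lesssim\|f-\phi*f\|_2$, and one concludes in the same way.

We take two facts from \cite[Proposition~2.4 and proof of Lemma~4.5]{RW}. For a ball $B$ of radius $r\ge2$, the supremum $S(B)$ of $|\int_M\xi|/|\partial M|$ over sets $M\subset B$ of finite perimeter satisfies
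\begin{equation}\label{S}
\E S(B)\lesssim(\log r)^{\frac34},\qquad\P\{|S(B)-\E S(B)|>t\}\le2e^{-ct^2}.
\end{equation}
Moreover, $\P\{\sup_{B_1(x)}|\xi|>t\}\le Ce^{-ct^2}$ for every $x$.

\subsection{Local minimizers and small-scale regularity}\label{s:small}
We call $m$ a \emph{local minimizer} in an open ball $B$ if no perturbation with compact support in $B$ lowers the energy. No boundary condition is prescribed, so restrictions of minimizers in the whole plane are included. Since $\xi$ is locally bounded, $J_m$ is a relatively closed, embedded $C^1$ curve in $B$, possibly disconnected \cite[Theorems~21.8 and~28.1]{Mag}. By the first variation, its curvature is bounded by $\eps\sup_B|\xi|$. We orient $J_m$ so that $\{m=1\}$ lies on its left.

\subsection{Related literature}
\emph{Regularity.} The proof of \eqref{RW} shows that $m$ minimizes the perimeter up to a factor $1+\eta$, and sums a tilt $\sqrt\eta$ over the dyadic scales. Cheng, Otto and Palmieri \cite{COP} sharpened this argument for a model with a polygonal cut-off; see also \cite[Section~2]{OP}. At distance $\ell$ in $B_R$ it gives an oscillation $\sqrt\eta\log\ell$ with $\eta\sim\eps((\log\ell)^{3/4}+(\log R)^{1/2})$. For $\ell\sim R$ this corresponds to the exponent $\frac4{11}$. In their regime $\eps\sim(\log R)^{-3/4}$ it gives flatness for $\log\ell\ll(\log R)^{1/8}$. For our cut-offs, \eqref{upper} gives $\log\ell\ll(\log R)^{1/4}$ in that regime.

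\emph{The linearized model.} For graphs, with the Dirichlet energy in place of the length, the slope $\eps^{2/3}$ is dictated by scaling. Otto, Palmieri and Wagner \cite{OPW} obtained scale-by-scale bounds and Lipschitz continuity up to a logarithm. Dembin, Elboim and Peled \cite{DEP} obtained two-sided tail bounds for the height. Otto and Palmieri \cite{OP} determined the maximal action per unit length up to a bounded error, using estimates that are locally uniform in the boundary data. Propositions~\ref{p:alpha} and~\ref{p:box} below are modeled on these estimates. Those works rely on an invariance under shears, which \eqref{energy} does not have.

\emph{Other ideas we use.} The description of the field term by winding numbers comes from the arXiv version of \cite{DW} and is also used in \cite{COP}. The triangle construction behind \eqref{growth} is a variant of those in \cite{LS,DW}. Bounding transversal deviations by energy fluctuations is a standard device in first-passage percolation, see e.g.\ \cite{NP}.

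\section{Strategy of proof}

From now on $\eps$ is smaller than a universal constant, and
\[
\kappa:=\eps^{2/3},\qquad\text{so that}\qquad\eps\sqrt\kappa=\kappa^2 .
\]
Bending a curve of length $\ell$ by a slope $s$ costs a length $s^2\ell$ and changes the field term by about $\eps\sqrt s\,\ell$. The two balance at $s=\kappa$. Comparison with a segment cannot detect this, because the minimizer also gains about $\kappa^2\ell\log\ell$ from all smaller scales. We show that this gain is deterministic and isotropic up to errors of order $\kappa^2\ell$, so that it cancels when two curves are compared. We then control these errors jointly over the scales.

All curves are Lipschitz and oriented. For a curve $\gamma$ from $p$ to $q$, let $|\gamma|$ be its length. Let $w_\gamma$ be the winding number of $\gamma$ closed by the segment from $q$ to $p$. The \emph{excess}, \emph{height} and \emph{action} of $\gamma$ are
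\[
\Exc(\gamma)=|\gamma|-|p-q|,\qquad H(\gamma)=\max_{x\in\gamma}\dist(x,[p,q]),\qquad A(\gamma)=\eps\xi(w_\gamma)-\Exc(\gamma).
\]
If $\gamma$ is cut into consecutive pieces $\gamma_i$, and $P$ is the polygon through the cut points, then
\begin{equation}\label{add}
w_\gamma=w_P+\sum_iw_{\gamma_i},\qquad A(\gamma)=A(P)+\sum_iA(\gamma_i).
\end{equation}
A curve is \emph{admissible} if each of its subarcs is at most twice as long as its chord. We set
\begin{gather*}
A_s(p,q)=\sup\{A(\gamma)\mid\gamma\text{ admissible from $p$ to $q$},\ H(\gamma)\le s|p-q|\}\ \ge0,\\
\alpha(\ell)=\ell^{-1}\,\E A_\kappa(0,\ell e_1).
\end{gather*}

Let $\eta_0=10^{-8}$, and call a ball $B$ \emph{tame} if $\eps S(B)\le\eta_0$. By \eqref{S} we can fix $L_0=\exp(c_0\eps^{-4/3})$ such that all balls of radius at most $L_0^2$ satisfy
\begin{equation}\label{tame}
\eps\,\E S(B)\le\eta_0/2,\qquad\P\{B\text{ is not tame}\}\le2e^{-c/\eps^2}.
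\end{equation}
\emph{All lengths below are at most a constant multiple of $L_0$.} By the coarea formula, curves in $B$ satisfy
\begin{equation}\label{coarea}
|\xi(w_\gamma)|\le S(B)\big(|\gamma|+|p-q|\big).
\end{equation}
In particular, $0\le\alpha\le\frac12$.

\subsection{Deterministic ingredients}

\begin{definition}
A \emph{minimizing arc} is a $C^1$ curve each of whose subarcs $\gamma$, with endpoints $p,q$, satisfies $|\gamma|\le(1+3\eta_0)|p-q|$ and $A(\gamma)\ge A_\kappa(p,q)$.
\end{definition}

\begin{proposition}[Reduction to curves]\label{p:curves}
Let $m$ be a local minimizer in a tame ball $B_r(z)$. Then $J_m$ contains no loops, at most one of its components meets $B_{r/6}(z)$, and every arc of $J_m$ contained in $B_{r/2}(z)$ is a minimizing arc.
\end{proposition}

A \emph{box} of \emph{scale} $\ell$ and \emph{width} $b$ is a rectangle which, in suitable Cartesian coordinates, is
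\[
Q=[-\ell,\ell]\times[-b\kappa\ell,b\kappa\ell],\qquad1\le b\le\frac1{100\kappa}.
\]
A pair $p,q\in Q$ is \emph{long} if $|p_1-q_1|\ge\ell/10$. This holds whenever $|p-q|\ge\ell/9$. A curve in $Q$ is long if its pair of endpoints $p,q$ is long. Fix a parameter $0<\delta\le\frac14$. Let $Y_1(Q),\dots,Y_4(Q)$ be the smallest nonnegative numbers such that
\begin{align*}
\eps|\xi(\mathbf 1_\Delta)|&\le Y_1&&\text{for all triangles }\Delta\subset Q,\\
A_\kappa(p,q)&\ge\alpha(\ell)|p-q|-Y_2&&\text{for all long pairs }p,q\in Q,\\
A(\gamma)&\le\alpha(\ell)|p-q|+Y_3&&\text{for all long admissible }\gamma\subset Q,\\
A(\gamma)&\le\alpha(\delta\ell)|p-q|+Y_4&&\text{for all such $\gamma$ with }H(\gamma)\le\delta\kappa|p-q|.
\end{align*}
We measure them in units of $\kappa^2\sqrt b\,\ell=\frac12\eps|Q|^{1/2}$:
\[
Z(Q)=1+\frac{\max_iY_i(Q)}{\kappa^2\sqrt b\,\ell}.
\]
No constant depends on $\delta$ until $\delta$ is chosen in Section~\ref{s:main}.

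\begin{proposition}[One-step estimates]\label{p:step}
Let $Q$ be a box of scale $\ell$ and width $b$. Let $\gamma\subset Q$ be a long minimizing arc from $p$ to $q$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $x\in\gamma$ and the pairs $p,x$ and $x,q$ are long, then $\dist(x,[p,q])\lesssim\kappa\ell\,b^{1/4}Z(Q)^{1/2}$.
\item If $H(\gamma)\le\delta\kappa|p-q|$, then $\alpha(\ell)-\alpha(\delta\ell)\le20\kappa^2\sqrt b\,Z(Q)$.
\end{enumerate}
\end{proposition}

Part (a) drives the upper bound. Part (b) will show that a minimizing arc can rarely be much flatter than slope $\kappa$.

\subsection{Stochastic ingredients}

The first ingredient says that the expected action hardly depends on the position and direction of the segment, and that it increases with the scale.

\begin{proposition}\label{p:alpha}
For $b\ge1$ and $|p-q|=\ell$,
\begin{gather}
|\E A_{b\kappa}(p,q)-\alpha(\ell)\ell|\lesssim\kappa^2\ell\log(2b),\label{iso}\\
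|\alpha(\ell)-\alpha(\ell')|\lesssim\kappa^2\big(1+|\log(\ell/\ell')|\big),\qquad\alpha(\ell)\lesssim\kappa^2\log(2+\kappa\ell).\label{slow}
\end{gather}
For integers $n\ge1$ with $4^{-n}\ell\ge1/\kappa$,
\begin{equation}\label{growth}
\alpha(\ell)-\alpha(4^{-n}\ell)\ge(c\sqrt n-C)\kappa^2.
\end{equation}
\end{proposition}

\begin{proposition}\label{p:box}
Every box of width $b$ satisfies $\E Z(Q)^2\lesssim\log(2b)$.
\end{proposition}

A box is a \emph{grid box} if its scale is $2^k$ with an integer $k\ge0$, its width is a power of two, the angle of its first axis lies in $\kappa\Z\cap[0,2\pi)$, and its center lies in the correspondingly rotated lattice $2^{k-2}\Z\times2^k\kappa\Z$.

A \emph{chain} is a sequence of grid boxes $Q_0,\dots,Q_n$, where $Q_k$ has scale $2^k$ and width $b_k$, with the following properties for $k<n$: the box $Q_k$ meets $Q_{k+1}$, their first axes form an angle of at most $5\kappa b_{k+1}$, and $b_k\le2b_{k+1}$. A family of $N$ chains with the same $n$ is \emph{separated} if the $N$ sets $\bigcup_k4Q_k$ are disjoint and all boxes meet a common ball of radius $4^n$ centered in $B_R$. Here $4Q$ is the concentric dilate of $Q$.

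\begin{proposition}\label{p:chain}
Let $R\ge24$ and $\lambda\ge\log R$. With probability at least $1-e^{-\lambda}/10$, the following holds for boxes of scale at most $\min\{4R,L_0\}$. Every grid box meeting $B_R$ satisfies
\begin{equation}\label{single}
Z(Q)^2\lesssim\lambda+\log\tfrac1\kappa .
\end{equation}
Every separated family $\mathcal F$ of $N$ chains satisfies
\begin{equation}\label{family}
\sum_{Q\in\mathcal F}Z(Q)^2\lesssim\lambda+N\log\tfrac1\kappa+\sum_{Q\in\mathcal F}\log\big(2b(Q)\big).
\end{equation}
\end{proposition}

The point of \eqref{family} is that $\lambda$ is paid only once for all the scales together.

\section{Proof of the deterministic ingredients}

We begin with three elementary facts. First, by the geometry of the ellipse,
\begin{equation}\label{ellipse}
\dist(x,[p,q])^2\le\big(|p-x|+|x-q|\big)\big(|p-x|+|x-q|-|p-q|\big).
\end{equation}
In particular, minimizing arcs satisfy $H(\gamma)\le\sqrt{3\eta_0}\,|\gamma|$. Second,
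\begin{equation}\label{strip}
\text{an admissible curve within distance $d$ of a line has height at most $4d$.}
\end{equation}
Indeed, project onto the line. A point that projects between the endpoints is within $2d$ of the chord. Any other point lies on a subarc joining an endpoint to a point with the same projection, and this subarc has length at most $4d$.

Third, let $\Gamma$ be a minimizing arc parametrized by arc length. For a compact interval $I$, write $H(I)=H(\Gamma|_I)$. Let $\theta(I)$ be the angle of the chord of $\Gamma|_I$, chosen continuously in $I$ and equal to the tangent angle $\theta(t)$ when $I=\{t\}$. Then
\begin{equation}\label{tilt}
|\theta(I')-\theta(I)|\le10\,\frac{H(I)}{|I|}\le\frac1{10}\qquad\text{if }I'\subset I\text{ and }|I'|\ge|I|/4 .
\end{equation}
Indeed, the sine of the difference is at most $9H(I)/|I|$ in modulus, and $I$ can be shrunk continuously to $I'$.

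\begin{lemma}\label{l:exist}
Let $K$ be a compact convex subset of a tame ball, and $p,q\in K$. Then $A$ has a maximizer among the curves from $p$ to $q$ in $K$. Each subarc of a maximizer has nonnegative action and is at most $1+3\eta_0$ times as long as its chord.
\end{lemma}

\begin{proof}
By \eqref{coarea}, a curve with $A\ge0$ is at most $\frac{1+\eta_0}{1-\eta_0}$ times as long as its chord. So a maximizing sequence has bounded length. A subsequence converges uniformly, its winding numbers converge in $L^1$, and the limit is a maximizer. By \eqref{add}, replacing a subarc $\gamma'$ by its chord changes the action by $-A(\gamma')$. Hence $A(\gamma')\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:curves}]
The function $u=\mathbf 1_{\{m=1\}}$ minimizes $\int|\nabla u|-\eps\int\xi u$ among indicator functions, under compactly supported perturbations. It also does so among integer-valued functions $u'$. Indeed, by the coarea formula the energy of $u'$ is that of $\mathbf 1_{\{u'\ge1\}}$ plus terms $|\partial M|\pm\eps\int_M\xi$, where $M=\{u'\ge j\}$ with $j\ge2$ or $M=\{u'<j\}$ with $j\le0$. These terms are nonnegative in a tame ball.

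Let $\gamma$ be an arc of $J_m$ and $\gamma'$ a curve in $B_r(z)$ with the same endpoints. Passing to $u'=u+w_{\gamma'}-w_\gamma$ increases the total variation by at most $|\gamma'|-|\gamma|$. Therefore $A(\gamma)\ge A(\gamma')$. Taking for $\gamma'$ the chord gives $|\gamma|\le(1+3\eta_0)|p-q|$, which excludes loops. If $\gamma\subset B_{r/2}(z)$, all competitors for $A_\kappa(p,q)$ lie in $B_r(z)$, so $A(\gamma)\ge A_\kappa(p,q)$.

For almost every $\rho<r$, replace $u$ in $B_\rho(z)$ by the constant that agrees with its trace on at least half of the circle. Minimality and tameness give $\int_{B_\rho(z)}|\nabla u|\le(1+3\eta_0)\pi\rho$. Two components meeting $B_{r/6}(z)$ would have total length at least $4(\rho-r/6)$ in $B_\rho(z)$. Since $\frac{10}3>(1+3\eta_0)\pi$, this is impossible for $\rho$ close to $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:step}]
Let $D=|p-x|+|x-q|-|p-q|$. Cutting $\gamma$ at $x$ and using \eqref{add},
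\[
\alpha(\ell)|p-q|-Y_2\le A(\gamma)\le\alpha(\ell)\big(|p-q|+D\big)+2Y_3+Y_1-D .
\]
As $\alpha\le\frac12$, we get $D\lesssim\kappa^2\sqrt b\,\ell Z(Q)$, and (a) follows from \eqref{ellipse}. For (b), use
\[
\alpha(\ell)|p-q|-Y_2\le A(\gamma)\le\alpha(\delta\ell)|p-q|+Y_4\quad\text{and}\quad|p-q|\ge\ell/10.\qedhere
\]
\end{proof}

The next lemma provides the variance bounds for Section~\ref{s:stoch}.

\begin{lemma}\label{l:w}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item An admissible curve $\gamma$ contained in a convex set $K$ satisfies
\[
\int w_\gamma^2\le\int w_\gamma^4\lesssim|K|,\qquad\|w_\gamma-\Pi w_\gamma\|_2^2\lesssim|\gamma|.
\]
\item Let $\gamma,\gamma':[0,\ell]\to\R^2$ be $2$-Lipschitz with the same endpoints. Assume that the time $\gamma$ spends in any ball is $\lesssim$ its radius. Then
\[
\|\Pi(w_\gamma-w_{\gamma'})\|_2^2\lesssim\int_0^\ell|\gamma-\gamma'|^2dt .
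\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Admissibility gives $\int_{B_\rho(x)}|\nabla w_\gamma|\lesssim\rho$ for all balls. With \eqref{cutoff}, this proves the second claim. By the Poincar\'e inequality it also bounds the BMO norm of $w_\gamma$. The set $\{w_\gamma\ne0\}\subset K$ is covered, up to a null set, by the maximal dyadic squares in which it has density above $\frac18$. Their total area is at most $8|K|$. On each of them, $w_\gamma$ vanishes on at least half of the area, so the John--Nirenberg inequality bounds the mean of $w_\gamma^4$. Finally, $w_\gamma^2\le w_\gamma^4$ because $w_\gamma$ is integer-valued.

(b) Put $D=|\gamma-\gamma'|$. Up to sign, $w=w_\gamma-w_{\gamma'}$ is the degree of the map $\Phi(t,s)=(1-s)\gamma(t)+s\gamma'(t)$, whose Jacobian is at most $2D(t)$. By the area formula,
\[
\int_{B_2(x)}|w|\le2\int_0^\ell D(t)k_t(x)\,dt,\qquad k_t(x)=\big|\{s\in[0,1]\mid\Phi(t,s)\in B_2(x)\}\big| .
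\]
We have $\|k_t\|_1\lesssim1$ and $\|k_t\|_\infty\lesssim(1+D(t))^{-1}$, so $\int k_tk_{t'}\lesssim(1+D(t))^{-1}$. If $D(t')\le D(t)$, this integral vanishes unless $|\gamma(t')-\gamma(t)|\le2D(t)+4$. Such $t'$ form a set of measure $\lesssim1+D(t)$. Hence, by \eqref{cutoff} and symmetry,
\[
\|\Pi w\|_2^2\lesssim\iint_{D(t')\le D(t)}D(t)^2\Big(\int k_tk_{t'}\Big)dt'\,dt\lesssim\int_0^\ell D^2dt.\qedhere
\]
\end{proof}

\section{Proof of the stochastic ingredients}\label{s:stoch}

We call a random variable $F$ \emph{$L$-Lipschitz} if shifting $\zeta$ by $\varphi\in L^2$ changes it by at most $L\|\varphi\|_2$. For functions of $\xi$ it suffices to check this for shifts of $\xi$, since $\Pi$ is a contraction. Gaussian concentration \cite[Theorem~4.5.7]{Bog} gives, for $L$-Lipschitz variables,
\begin{equation}\label{conc}
\P\{|F-\E F|>t\}\le2e^{-t^2/(2L^2)},\qquad\E\max_{i\le K}|F_i-\E F_i|\lesssim L\sqrt{\log(2K)} .
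\end{equation}
By Lemma~\ref{l:w}(a), $A_s(p,q)$ is $C\eps\sqrt s\,|p-q|$-Lipschitz for $s\lesssim1$.

We will concatenate admissible curves, and the result need not be admissible. Consider curves of length $\lesssim\ell$ in a fixed region of diameter $\lesssim\ell$, and let $s\lesssim1$. Let $B$ be a sufficiently large ball of radius $\sim1+\ell$ around this region. By Lemma~\ref{l:exist} and \eqref{coarea}, all such curves with $H(\gamma)\le s|p-q|$ satisfy
\begin{equation}\label{err}
A(\gamma)\le A_s(p,q)+\mathcal E,\qquad\mathcal E:=C\ell\,\eps S(B)\mathbf 1_{\{B\text{ not tame}\}}.
\end{equation}
By \eqref{S} and \eqref{tame}, $\E\mathcal E\lesssim\kappa^2\ell$.

\subsection{Chaining arguments and the expected action}

The following lemma says that the cut-off affects the expected action no more than a single scale does. It is our substitute for shear invariance.

\begin{lemma}\label{l:uv}
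Let $s>0$, $\ell=|p-q|$ and $\ell'=|p'-q'|\in[\ell/2,2\ell]$. Then
\[
\big|\E A_s(p,q)/\ell-\E A_s(p',q')/\ell'\big|\lesssim\kappa^2 .
\]
If $\ell\le2/\kappa$, then $\E A_s(p,q)\lesssim\kappa^2\ell$.
\end{lemma}

\begin{proof}
Admissible curves have $H\le|p-q|$, so we may assume $s\le1$. Let $T$ be the orientation-preserving similarity taking $p,q$ to $p',q'$. Let $U$ be the unitary map $Uf=(\ell/\ell')f\circ T^{-1}$, and put $\xi'=U^{-1}\Pi U\zeta$. Then $A_s(p',q')/\ell'$ has the law of $A'_s(p,q)/\ell$, where $A'$ is the action for the noise $\xi'$. This noise also satisfies \eqref{cutoff} and \eqref{err}.

\emph{Step 1 (Classes of curves).} Let $N=\lceil\kappa\ell/2\rceil$ and $h=\ell/N\le2/\kappa$. If $\ell\ge1/\kappa$, then $h\ge1/\kappa$. Parametrize the admissible curves from $p$ to $q$ on $[0,\ell]$ with constant speed $v\in[1,2]$. For $0\le i\le N$, let $\gamma^i$ be the restriction of $\gamma$ to $I_i=[(i-1)h,(i+1)h]\cap[0,\ell]$. The intervals with even $i$ tile $[0,\ell]$, and so do those with odd $i$. Let $P^0_\gamma$ and $P^1_\gamma$ be the corresponding piecewise affine interpolations, and set
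\[
W_\gamma=\sum_iw_{\gamma^i}=2w_\gamma-w_{P^0_\gamma}-w_{P^1_\gamma}.
\]
The polygons have speed between $\frac12$ and $2$, and a ball of radius $\rho$ meets $\lesssim1+\rho/h$ of their edges. So they, like $\gamma$, satisfy the hypothesis of Lemma~\ref{l:w}(b).

For $\tau\ge1$, let $\mathcal C_\tau$ be the class of these curves with $\sum_i\Exc(\gamma^i)\le\tau^2\kappa^2\ell$. Let $v_i$ be the vector of length $v$ in the direction of the chord of $\gamma^i$. For $\gamma\in\mathcal C_\tau$,
\begin{equation}\label{H1}
\sum_i\int_{I_i}|\dot\gamma-v_i|^2=2v\sum_i\Exc(\gamma^i)\le4\tau^2\kappa^2\ell .
\end{equation}

\emph{Step 2 (Chaining).} For $k\ge0$ put $\rho_k=2^{-k}\tau\kappa h$, and sample $\gamma\in\mathcal C_\tau$ at $x_j=\gamma(j2^{-k}h)$, $0\le j\le2^kN$. Any two consecutive sampling intervals lie in a common $I_i$. Thus, if $\bar\gamma$ interpolates the $x_j$ affinely, \eqref{H1} gives
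\[
\int_0^\ell|\gamma-\bar\gamma|^2\lesssim\ell\rho_k^2,\qquad\sum_j|x_{j+1}-2x_j+x_{j-1}|\lesssim\tau\kappa\ell=2^kN\rho_k .
\]
Round the $x_j$ to $\rho_k\Z^2$. In units of $\rho_k$, the second differences of the rounded points are integer vectors of total norm $\lesssim2^kN$. They determine the rounded points, because the endpoints are fixed. This divides $\mathcal C_\tau$ into at most $\exp(C2^kN)$ cells. Two curves in one cell have $L^2$ distance $\lesssim\sqrt\ell\rho_k$, and so do their polygons $P^0$ and $P^1$.

Let $X_\gamma=\xi(W_\gamma)$. Let $X'_\gamma=(\xi-\xi')(w_\gamma)$ if $\ell\ge1/\kappa$, and $X'_\gamma=0$ otherwise. By Lemma~\ref{l:w}(b), the increments of both Gaussian processes within a cell have standard deviation $\lesssim\sqrt\ell\rho_k$. The variables themselves have standard deviation $\lesssim\sqrt\ell\rho_0$. For $X_\gamma$ this follows from Lemma~\ref{l:w}(b), since \eqref{H1} gives $\int|\gamma-P_\gamma^j|^2\lesssim\ell\rho_0^2$. For $X'_\gamma$ it follows from Lemma~\ref{l:w}(a), since $\rho_0\ge1$ when $\ell\ge1/\kappa$. Dudley's entropy bound and concentration now show that $V_\tau=\eps\sup_{\mathcal C_\tau}(|X_\gamma|+|X'_\gamma|)$ satisfies
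\[
(\E V_\tau^4)^{1/4}\lesssim\eps\sum_{k\ge0}\sqrt{2^kN\ell}\,\rho_k\lesssim\eps\tau\kappa\ell\sqrt h\lesssim\tau\kappa^2\ell .
\]
Hence $V=1+\sum_{\tau=1,2,4,\dots}\tau^{-3/2}V_\tau/(\kappa^2\ell)$ has $\E V^4\lesssim1$.

\emph{Step 3 (Conclusion).} Suppose the ball in \eqref{err} is tame. Let $\gamma$ be a maximizer for $A_s(p,q)$, given by Lemma~\ref{l:exist}. Since $A(\gamma^i)\ge0$, we have $\sum_i\Exc(\gamma^i)\le\eps X_\gamma$. Let $\tau\ge1$ be the smallest power of two with $\gamma\in\mathcal C_\tau$. Then $\tau^2/4\le\tau^{3/2}V$, so $\tau\le16V^2$ and $V_\tau\le64V^4\kappa^2\ell$.

If $\ell\le2/\kappa$, then $N=1$ and $W_\gamma=2w_\gamma$. So $A_s(p,q)\le64V^4\kappa^2\ell+\mathcal E$ almost surely. This proves the second claim, and with it the first for $\ell\le1/\kappa$. If $\ell\ge1/\kappa$, we get
\[
A_s(p,q)\le A'_s(p,q)+64V^4\kappa^2\ell+\mathcal E .
\]
Take expectations, and repeat the argument with $\xi$ and $\xi'$ exchanged.
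\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:alpha}]
\emph{Step 1 (Proof of \eqref{iso} and \eqref{slow}).} Lemma~\ref{l:uv} gives \eqref{slow} by iteration. It also gives \eqref{iso} for $b=1$, and hence the lower bound on $\E A_{b\kappa}\ge\E A_\kappa$. For the upper bound, divide $[p,q]$ into $K=\lceil b\rceil$ equal segments $[p_{i-1},p_i]$. Competitors for the $A_{b\kappa}(p_{i-1},p_i)$ concatenate to a curve of height at most $\kappa\ell$. By \eqref{add}, \eqref{err} and the iterated Lemma~\ref{l:uv},
\[
\E A_\kappa(p,q)+C\kappa^2\ell\ge\sum_i\E A_{b\kappa}(p_{i-1},p_i)\ge\E A_{b\kappa}(p,q)-C\kappa^2\ell\log(2K).
\]

\emph{Step 2 (A polygon for \eqref{growth}).} Put $K=4^n$ and $a=\kappa/n$. For $0\le j<n$, divide $[0,\ell]$ into $4^j$ equal intervals $I$, and let $\phi_I(t)=a\dist(t,\R\setminus I)$. Starting from $f_0=0$, define
\[
\Delta_I=\{x\mid0<x_2-f_j(x_1)<\phi_I(x_1)\},\qquad\Delta'_I=\{x\in\Delta_I\mid x_2-f_j(x_1)>a|I|/4\},
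\]
and $f_{j+1}=f_j+\sum_I\chi_I\phi_I$, where $\chi_I=\mathbf 1\{\zeta(\mathbf 1_{\Delta_I'})>0\}$.

Triangles of later generations do not meet $\Delta'_I$. Indeed, if $\chi_I=1$ they lie above $\Delta_I$, and if $\chi_I=0$ they rise at most $a|I|/6$ above $f_j$. So, conditionally on the earlier choices, $\zeta$ is still white noise on the triangles of generation $j$. As $|\Delta'_I|=a|I|^2/16$, we get $\E[\chi_I\zeta(\mathbf 1_{\Delta_I})]=c\sqrt a\,|I|$. Let $P$ be the graph of $f_n$, traversed from right to left. Then $w_P=\sum_I\chi_I\mathbf 1_{\Delta_I}$, so
\begin{equation}\label{gain}
\eps\,\E\zeta(w_P)=c\,\eps n\sqrt a\,\ell=c\sqrt n\,\kappa^2\ell .
\end{equation}
The polygon $P$ has $K$ edges of horizontal extent $\ell/K$ and slope at most $\kappa$. It satisfies $\Exc(P)\le\kappa^2\ell$ and $H(P)\le\frac23\kappa\ell$, and it takes at most $2^K$ values.

\emph{Step 3 (Adding the smaller scales).} For a possible value $P'$ of $P$, with edges $\sigma$, let
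\[
F(P')=\sum_\sigma A_\kappa(\sigma)+\eps(\xi-\zeta)(w_{P'}).
\]
By Step 1, $\E F(P')\ge\ell(\alpha(\ell/K)-C\kappa^2)$. The terms $A_\kappa(\sigma)$ depend on $\xi$ in regions with bounded overlap. By Lemma~\ref{l:w}(a) and $\ell\ge K/\kappa$, the Lipschitz constant of $F(P')$ is therefore
\[
\lesssim\kappa^2\ell/\sqrt K+\eps\sqrt\ell\lesssim\kappa^2\ell/\sqrt K .
\]
Thus \eqref{conc} gives $\E\min_{P'}F(P')\ge\ell(\alpha(\ell/K)-C\kappa^2)$. Replacing each edge of $P$ by a competitor for $A_\kappa(\sigma)$ produces a curve of height at most $\kappa\ell$. Hence
\[
A_\kappa(\ell e_1,0)+\mathcal E\ge\eps\zeta(w_P)-\Exc(P)+\min_{P'}F(P').
\]
Taking expectations and using \eqref{gain} and \eqref{iso} proves \eqref{growth}.
\end{proof}

\subsection{Concentration arguments}

Each $Y_i(Q)$ is built by suprema and infima from functions $\pm\eps\xi(w)+\text{const}$. Here $w$ is supported in $4Q$, and $\int w^4\lesssim|Q|$ by Lemma~\ref{l:w}(a). By H\"older's inequality,
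\begin{equation}\label{lip}
|Z(Q;\xi+\varphi)-Z(Q;\xi)|\lesssim|Q|^{-1/4}\|\varphi\|_{L^{4/3}(4Q)}\lesssim\|\varphi\|_{L^2(4Q)} .
\end{equation}
The same holds for each $Y_i(Q)/(\eps|Q|^{1/2})$.

\begin{proof}[Proof of Proposition~\ref{p:box}]
By \eqref{conc} and \eqref{lip}, it suffices to show
\begin{equation}\label{EY}
\E Y_i(Q)\lesssim\kappa^2\ell\sqrt{b\log(2b)},\qquad i=1,\dots,4 .
\end{equation}
Steps 1 and 2 only use $b\kappa\le1$.

\emph{Step 1 (Triangles).} Map $Q$ affinely to a square and round the vertices. This shows that the indicators of triangles in $Q$ can be covered by $\lesssim t^{-12}$ balls of radius $t|Q|^{1/2}$ in $L^2$, for $0<t<1$. Dudley's bound gives $\E Y_1\lesssim\eps|Q|^{1/2}$.

\emph{Step 2 (Lower bound on the action).} Let $p,q$ be long. The line through them has slope at most $20b\kappa$. For $k\ge1$ define a point $p_k$ as follows. Round the abscissa of $p+2^{-k}(q-p)$ to $2^{-k-10}\ell\Z$, and round the ordinate of the line at the new abscissa to $2^{-k-10}\kappa\ell\Z$. Define $q_k$ likewise from $q+2^{-k}(p-q)$, so that $q_1=p_1$.

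Let $P$ be the infinite polygon $\dots,p_2,p_1,q_2,\dots$ from $p$ to $q$. Its edges of generation $k$, namely $[p_{k+1},p_k]$ and $[q_k,q_{k+1}]$, have length $\sim2^{-k}\ell$. They belong to a set of at most $(2^kb)^C$ segments that does not depend on $p,q$. All edges form an angle $\lesssim\kappa$ with $[p,q]$, so $\Exc(P)\lesssim\kappa^2\ell$. They have length at most $|p-q|/2$, and $H(P)\le\kappa|p-q|/2$. Hence competitors for the $A_\kappa(\sigma)$ along the edges $\sigma$ concatenate to a curve of height at most $\kappa|p-q|$.

Let $T_\sigma$ be the signed indicator of the region between $\sigma$ and the axis of $Q$, so that $w_P=\sum_\sigma T_\sigma-T_{[p,q]}$. Put $X_\sigma=A_\kappa(\sigma)+\eps\xi(T_\sigma)$. The identity \eqref{add} extends to this countable concatenation by $L^1$ convergence. With \eqref{err} it yields
\[
A_\kappa(p,q)\ge\sum_\sigma X_\sigma-2Y_1-C\kappa^2\ell-\mathcal E .
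\]
For $\sigma$ of generation $k$, Proposition~\ref{p:alpha} gives $\E X_\sigma\ge|\sigma|(\alpha(\ell)-Ck\kappa^2)$, and $X_\sigma$ is $C\eps(2^{-k}|Q|)^{1/2}$-Lipschitz. By \eqref{conc}, the maximum $D_k$ of $|X_\sigma-\E X_\sigma|$ over all possible edges of generation $k$ satisfies
\[
\E D_k\lesssim\eps|Q|^{1/2}2^{-k/2}\sqrt{k+\log b}.
\]
Since $\sum_\sigma|\sigma|\ge|p-q|$, we have $Y_2\le2\sum_kD_k+2Y_1+C\kappa^2\ell+\mathcal E$. This proves \eqref{EY} for $i=2$.

\emph{Step 3 (Upper bound on the action).} Let $\gamma\subset Q$ be long and admissible. Prolong its chord to the abscissas $\pm2\ell$, and round the two ordinates to $\kappa\ell\Z$. This gives points $p'$ beyond $p$ and $q'$ beyond $q$, with $\lesssim b^2$ possibilities. The pairs $p',p$ and $q,q'$ are long in the concentric rectangle $Q'$ of scale $2\ell$ and width $31b$, to which Steps 1 and 2 apply. The polygon $p'pqq'$ has action at least $-2Y_1(Q')-C\kappa^2\ell$.

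Extend $\gamma$ by competitors for $A_\kappa(p',p)$ and $A_\kappa(q,q')$. The extended curve has height $\lesssim b\kappa\ell$, so
\[
A(\gamma)\le A_{Cb\kappa}(p',q')-\alpha(2\ell)\big(|p'-p|+|q-q'|\big)+2Y_2(Q')+2Y_1(Q')+C\kappa^2\ell+\mathcal E .
\]
By \eqref{conc} and Proposition~\ref{p:alpha}, the maximum of $|A_{Cb\kappa}(p',q')-\alpha(2\ell)|p'-q'||$ over all possible $p',q'$ has expectation $\lesssim\kappa^2\ell\sqrt{b\log(2b)}$. The triangle inequality and \eqref{slow} now give \eqref{EY} for $i=3$.

\emph{Step 4 (Very flat curves).} There is a set of $\lesssim(b/\delta)^2$ lines such that each curve $\gamma$ in the definition of $Y_4$ stays within $4\delta\kappa\ell$ of one of them, say $\mathcal L$. Along $\mathcal L$ place $\lesssim1/\delta$ boxes $Q_j$ of scale $\delta\ell$ and width $4$. Their centers are spaced by $\delta\ell/2$ over the part of $\mathcal L$ within $3\ell$ of the center of $Q$.

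Divide the projection of $[p,q]$ onto $\mathcal L$ into equal parts of length between $\delta\ell/10$ and $\delta\ell/5$. Cut $\gamma$ at the first times at which its projection reaches the interior division points. Each piece has length at most $\delta\ell/2$ and is a long curve in some $Q_j$, and each $Q_j$ is used boundedly often. Let $P$ be the polygon through the cut points. Writing $w_P$ in terms of regions between segments and $\mathcal L$, as in Step 2, shows that it is a signed sum of indicators of triangles, boundedly many in each $Q_j$. So \eqref{add} gives
\[
A(\gamma)\le\alpha(\delta\ell)|P|-\Exc(P)+CF_{\mathcal L}\le\alpha(\delta\ell)|p-q|+CF_{\mathcal L},\qquad F_{\mathcal L}=\sum_j(Y_1+Y_3)(Q_j).
\]
By Steps 1 and 3, $\E F_{\mathcal L}\lesssim\kappa^2\ell$. The sets $4Q_j$ have bounded overlap, so $F_{\mathcal L}$ is $C\sqrt\delta\,\kappa^2\ell$-Lipschitz. By \eqref{conc},
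\[
\E Y_4\lesssim\kappa^2\ell\big(1+\sqrt{\delta\log(2b/\delta)}\big)\lesssim\kappa^2\ell\sqrt{\log(2b)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:chain}]
There are at most $(R/\kappa)^C$ grid boxes in \eqref{single}. So \eqref{single} follows from Proposition~\ref{p:box}, \eqref{conc}, \eqref{lip} and a union bound, outside an event of probability $e^{-\lambda}/20$.

\emph{Step 1 (Almost orthogonality of scales).} Let $\varphi\in L^2$. Let $g$ be the decreasing rearrangement of $|\varphi|^{4/3}$, and $\bar g(a)=\frac1a\int_0^ag$. Along a chain, the areas $a_k=|4Q_k|$ satisfy $a_{k+1}\ge2a_k$. Since $\bar g$ is nonincreasing, Hardy's inequality gives
\[
\sum_k|Q_k|^{-1/2}\|\varphi\|_{L^{4/3}(4Q_k)}^2\lesssim\sum_ka_k\,\bar g(a_k)^{3/2}\lesssim\int_0^\infty\bar g^{3/2}\lesssim\|\varphi\|_2^2 .
\]
Apply this to $\varphi$ restricted to $\bigcup_k4Q_k$, and sum over the chains of a separated family $\mathcal F$. By \eqref{lip}, $F=(\sum_{Q\in\mathcal F}Z(Q)^2)^{1/2}$ is then $C$-Lipschitz. Put $\Lambda=\sum_{Q\in\mathcal F}\log(2b(Q))$. By Proposition~\ref{p:box} and \eqref{conc},
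\begin{equation}\label{tail}
\P\{F^2>C(\Lambda+t)\}\le2e^{-t}.
\end{equation}

\emph{Step 2 (Counting).} Given $Q_{k+1}$, there are $\lesssim b_{k+1}$ choices for each of the direction, the width and the center of $Q_k$. For the center, note that in the coordinates of $Q_k$ both boxes lie in a rectangle with sides $\lesssim2^k$ and $\lesssim b_{k+1}\kappa2^k$. So there are at most $(2b_{k+1})^C$ choices for $Q_k$. The center of the common ball, rounded to $\Z^2$, has $\lesssim R^2$ possible values. Given this point, each top box $Q_n$ has at most $(2^n/\kappa)^C$ possible values. For fixed $n$ and $N$, therefore,
\[
\sum_{\mathcal F}e^{-C\Lambda(\mathcal F)}\lesssim R^2(2^n/\kappa)^{CN}.
\]
Apply \eqref{tail} with $t=C'(\lambda+N\log\frac1\kappa+\Lambda)$. Since $\Lambda\ge N(n+1)\log2$ and $\lambda\ge\log R$, the sum of $2e^{-t}$ over all $n$, $N$ and $\mathcal F$ is at most $e^{-\lambda}/20$ if $C'$ is large.
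\end{proof}

\section{Proof of the main result}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{thm}]
The universal constants $\delta$ and $\mu_0\in(0,1)$ will be fixed in Steps 4 and 5. We work on the event on which
\begin{itemize}[leftmargin=*]
\item all balls of radius $2L_0$ with center in $\Z^2\cap B_{R+1}$ are tame;
\item $\sup_{B_R}|\xi|\le C\sqrt\lambda$;
\item the conclusions of Proposition~\ref{p:chain} hold for the amplitudes $\eps$, $2\eps$ and $\mu_0\eps$.
\end{itemize}
If the constant $c$ in the theorem is small enough, this event has probability at least $1-e^{-\lambda}$, and $4r\le L_0$ for all three amplitudes.

Proposition~\ref{p:curves} gives the claim about the component. We call this component $\Gamma$ and parametrize it by arc length. By Section~\ref{s:small},
\begin{equation}\label{curv}
|\dot\theta|\lesssim\eps\sqrt\lambda=(\kappa\lambda^{1/3})^{3/2}\le\kappa\lambda^{1/3}\le c^{1/3}.
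\end{equation}
Let $x\in J_m\cap B_{r/8}(z)$. Then $B_1(x)\subset B_{r/6}(z)$, so every point of $J_m\cap B_1(x)$ lies on $\Gamma$, within arc length $2$ of $x$. Hence $\bar\nu_1(x)$ is well defined and
\begin{equation}\label{avg}
|\bar\nu_1(x)-\nu(x)|\lesssim\eps\sqrt\lambda .
\end{equation}
In (i) it therefore suffices to estimate $\theta$.

If $\lambda\le\frac14\log\frac1\eps$, then $r\le\eps^{-1/4}$. In this case (ii) and (iii) are void, and (i) follows from \eqref{curv}, because $\eps\sqrt\lambda\,r\lesssim\kappa$. So we may assume $\log\frac1\kappa\lesssim\lambda$. Then \eqref{single} reads $Z(Q)^2\lesssim\lambda$. All parameter intervals below are mapped into $B_{r/2}(z)$, so they describe minimizing arcs.

\emph{Step 1 (Height bound).} Let $|I|\le2^k$. Round the direction of the chord of $\Gamma(I)$ and the position of the midpoint of this arc. This shows that $\Gamma(I)$ lies in a grid box of scale $2^k$, with direction within $\kappa$ of the chord, and of any prescribed dyadic width $b$ such that
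\begin{equation}\label{fit}
1+\frac{2H(I)}{2^k\kappa}\le b\le\frac1{100\kappa}.
\end{equation}
The widths chosen below satisfy the second inequality because $H(I)\le\sqrt{3\eta_0}|I|$.

Let $\beta=\sup_IH(I)/|I|$. For $|I|\le1$, \eqref{curv} gives $H(I)/|I|\lesssim\kappa\lambda^{1/3}$. For $2^{k-1}<|I|\le2^k$ with $k\ge1$, take a box of width $\lesssim1+\beta/\kappa$ and apply Proposition~\ref{p:step}(a) to the midpoint of the arc. Both halves have height at most $\beta|I|/2$, so
\[
H(I)/|I|\le\beta/2+C\kappa(1+\beta/\kappa)^{1/4}\lambda^{1/4}.
\]
Taking the supremum and absorbing, we find
\begin{equation}\label{height}
\beta\lesssim\kappa\lambda^{1/3}.
\end{equation}

\emph{Step 2 (The chain at a point).} For a parameter $t$ and $0\le k\le n$, let $I_k(t)=[t-2^{k-1},t+2^{k-1}]$. Let $b_k$ be the smallest power of two with
\[
b_k\ge1+\frac2{2^k\kappa}\max_{j\le k}H(I_j(t)).
\]
Then $b_k\le2b_{k+1}$, and $b_k\sim1+H(I_k(t))/(2^k\kappa)$ by \eqref{strip}. Choose grid boxes $Q_k\supset\Gamma(I_k(t))$ of width $b_k$ as in \eqref{fit}. The chords of $\Gamma(I_k(t))$ and $\Gamma(I_{k+1}(t))$ form an angle of at most $3H(I_{k+1}(t))/2^k\le3\kappa b_{k+1}$. So the $Q_k$ form a chain. Write $Z_k=Z(Q_k)$.

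Proposition~\ref{p:step}(a), for the arc $\Gamma(I_k(t))$ in $Q_k$, applies to every point of the middle half $\Gamma(I_{k-1}(t))$. With \eqref{strip} this gives
\begin{equation}\label{rec}
b_{k-1}^4\lesssim b_kZ_k^2,\qquad1\le k\le n .
\end{equation}
Take logarithms and sum. Since $b_n\le1/\kappa$,
\[
\sum_{k=0}^n\log(2b_k)\lesssim n+\log\tfrac1\kappa+\sum_{k=0}^n\log Z_k .
\]
We insert this in \eqref{family} and absorb the terms $\log Z$ into $Z^2$. Thus every separated family $\mathcal F$ of $N$ chains of this kind satisfies
\begin{equation}\label{sum}
\sum_{Q\in\mathcal F}\big(Z(Q)^2+\log b(Q)\big)\lesssim\lambda+N\big(n+\log\tfrac1\kappa\big).
\end{equation}

\emph{Step 3 (Proof of (i)).} For a single chain, \eqref{sum} gives $\sum_kZ_k^2\lesssim\lambda$, because $n\lesssim\log R\le\lambda$. By \eqref{rec} and Young's inequality, $b_{k-1}^3\le\frac12b_k^3+CZ_k^2$. By \eqref{height}, $b_n^3\lesssim\lambda$. Hence $\sum_kb_k^3\lesssim\lambda$. Now \eqref{curv}, \eqref{tilt} and H\"older's inequality yield
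\begin{equation}\label{telescope}
|\theta(t)-\theta(I_n(t))|\lesssim\kappa\lambda^{1/3}+\kappa\sum_{k=0}^nb_k\lesssim\kappa\lambda^{1/3}(n+1)^{2/3}.
\end{equation}

Let $x=\Gamma(t)$ and $y=\Gamma(t')$ lie in $B_{r/8}(z)$. The proof of Proposition~\ref{p:curves} shows $|t-t'|\le(1+3\eta_0)|x-y|$. If $|t-t'|\le1$, we conclude by \eqref{curv}. Otherwise choose $n$ with $2^{n-1}<|t-t'|\le2^n$. Then $I_n(t)\cup I_n(t')$ is an interval that is mapped into $B_{r/2}(z)$. By \eqref{tilt} and \eqref{height}, $|\theta(I_n(t))-\theta(I_n(t'))|\lesssim\kappa\lambda^{1/3}$. Together with \eqref{telescope} at $t$ and $t'$, this proves \eqref{upper}.

\emph{Step 4 (Proof of (ii)).} Let $n$ be the smallest integer with $4^n\ge\ell$, so that $2^n\ge\eps^{-3}$. Let $N=\lceil\lambda\rceil\le\eps^{-2}$. Divide the parameter interval of $\gamma$ into $N$ equal parts. They have length at least $2^{n-1}/\eps$. In each part we run the following construction, starting from its central interval $J_0$ of length $2^{n-1}$.

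Given $J_j$, let $J_j'$ be its middle half. Cut $J_j$ at a point of $J_j'$ where $\Gamma$ is farthest from the line through the endpoints of $\Gamma(J_j)$. By \eqref{strip}, this distance is at least $H(J_j')/4$. The chords of the two pieces are tilted in opposite directions, by angles that are small in view of \eqref{tilt}. Let $J_{j+1}$ be the piece with the larger angle. Then
\begin{equation}\label{greedy}
\tfrac14|J_j|\le|J_{j+1}|\le\tfrac34|J_j|,\qquad\theta(J_{j+1})\ge\theta(J_j)+\frac{H(J_j')}{4|J_j|}.
\end{equation}
The intervals shrink to a point $t$, and $\theta(J_j)$ increases to $\theta(t)$. Always choosing the smaller angle instead produces a point $t'\in J_0$ with $\theta(t')\le\theta(J_0)$.

The chains $Q_0,\dots,Q_n$ at the $N$ points $t$ form a separated family, since these points of $\Gamma$ have mutual distances $\gtrsim2^n/\eps$. As $\lambda\le N$ and $\log\frac1\kappa\lesssim n$, \eqref{sum} shows that one of the chains satisfies $\sum_k(Z_k^2+\log b_k)\lesssim n$. We keep this chain and its intervals $J_j$. By Markov's inequality there is a universal $M$, independent of $\delta$, such that
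\[
\sqrt{b_k}\,Z_k\le M\qquad\text{for all but at most $n/8$ indices }k\in\{0,\dots,n\}.
\]
By \eqref{growth} we can now fix $\delta$ so that
\[
\alpha(2^k)-\alpha(\delta2^k)>20M\kappa^2\qquad\text{whenever }\delta2^k\ge1/\kappa .
\]
Since $\log_2\frac1\kappa\le\frac29n$, the last condition excludes at most $n/4$ indices when $\eps$ is small.

Assign to $J_j$ the index $k$ with $2^{k-2}<|J_j|\le2^{k-1}$. This index starts at $n$ and drops by at most two in each step, so it takes at least $n/2$ values in $\{0,\dots,n\}$. At least $n/8$ of these values satisfy both displayed inequalities. For such a value, $J_j\subset I_k(t)$, and $\Gamma(J_j')$ is a long minimizing arc in $Q_k$. By Proposition~\ref{p:step}(b), its height exceeds $\delta\kappa$ times its chord, so $H(J_j')\ge\delta\kappa|J_j|/3$. Summing \eqref{greedy},
\[
\theta(t)-\theta(t')\ge\frac n8\cdot\frac{\delta\kappa}{12}\gtrsim\kappa\log\ell .
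\]
This is \eqref{lower}. If $\log\ell\ge C/\kappa$, the oscillation exceeds $2\pi$, and the remaining claims of (ii) follow from continuity and \eqref{avg}.

\emph{Step 5 (Proof of (iii)).} Let $p,q$ be the endpoints of $\gamma$. The minimum in (iii) equals $2\Exc(\gamma)/\ell$. For $\mu\in\{\mu_0,1,2\}$, let $A^{(\mu)}$ and $\alpha^{(\mu)}$ refer to the amplitude $\mu\eps$. Then
\begin{equation}\label{ampl}
\Exc(\gamma)=A^{(2)}(\gamma)-2A(\gamma),\qquad(1-\mu_0)\Exc(\gamma)=\mu_0A(\gamma)-A^{(\mu_0)}(\gamma).
\end{equation}
Let $\ell\le2^k<2\ell$. By \eqref{slow}, and by iterating \eqref{growth} with a large fixed $n$, we have $\alpha^{(\mu)}(2^k)\sim\mu^{4/3}\kappa^2\log\ell$. For small $\eps$ the constants here do not depend on $\mu$. By \eqref{fit} and \eqref{height}, for each amplitude $\gamma$ is a long admissible curve in a grid box of scale $2^k$ and width $\lesssim_\mu\lambda^{1/3}$. The definitions of $Y_2,Y_3$ and \eqref{single} then give
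\begin{align*}
A^{(\mu)}(\gamma)&\le\big(C\mu^{4/3}\log\ell+C_\mu\lambda^{2/3}\big)\kappa^2\ell,\\
A(\gamma)\ge A_\kappa(p,q)&\ge\big(C^{-1}\log\ell-C\lambda^{2/3}\big)\kappa^2\ell .
\end{align*}
Fix $\mu_0$ with $C\mu_0^{4/3}\le\mu_0/(2C)$. If $\lambda^{2/3}$ is a small enough multiple of $\log\ell$, then \eqref{ampl} and $A(\gamma)\ge0$ give $\Exc(\gamma)\sim\kappa^2\ell\log\ell$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{thm} with $R_j=2^j$ and $\lambda_j=\log R_j+\log\frac1{1-p_0}$, for all $j\ge5$ with $R_j\le\exp(c\eps^{-4/3})$. The exceptional probabilities sum to less than $1-p_0$. Given $x,y\in J_m\cap B_{R/16}$, take the smallest $j\ge5$ with $x,y\in B_{R_j/8}$. Then $R_j\le R$ and $\lambda_j\lesssim_{p_0}\log(|x|_++|y|_+)$. So \eqref{upper} in the ball $B_{R_j}$ is the claim.
\end{proof}

\end{document}
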